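\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bg}{{\bf G}}
\newcommand{\bt}{{\bf T}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\fx}{\mathfrak{X}}
\newcommand{\lp}{\mathfrak{p}}
\newcommand{\li}{\mathfrak{i}}
\newcommand{\lc}{\mathfrak{c}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{An analogue of Drinfeld's formal scheme\\ for every split simple group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
{\small
For every split, simply connected, simple group $G$ over a non-archimedean local field which is not of type $A$, we construct a regular formal scheme $\fx$ with a $G$-action. Its reduced subscheme is a normal crossings divisor whose dual complex is the Bruhat-Tits building $X$. We prove that the quotient of $\fx$ by any torsion-free cocompact lattice is algebraizable. This yields towers of projective varieties over the residue field with Hecke correspondences, including towers for $G_2$, $F_4$ and $E_8$. We also define a reduction map from the analytic space of $\fx$ onto $X$.

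\centerline{{\bf 2020 MSC:} 14G22, 20E42, 14G35, 20G25}}

\section*{Introduction}

The Bruhat-Tits building of $PGL_{d+1}$ over a local field $K$ is the target of a reduction map from Drinfeld's symmetric domain. This map comes from a regular formal scheme of dimension $d+1$, whose special fibre is a normal crossings divisor with the building as dual complex \cite{dr}. By theorems of Mumford, Mustafin and Kurihara \cite{mum,mus,ku}, its quotients by torsion-free cocompact lattices are algebraizable.

Werner \cite{we} compactified this building by seminorms and extended the reduction map to projective space. The compactification has since been carried over to all reductive groups, see \cite{rtw}. The uniformization theory has remained confined to type $A$. Van der Put and Voskuil \cite{pv} studied domains in the flag varieties of split groups, and Rapoport and Zink \cite{rz} introduced period domains. As Varshavsky points out in the introduction of \cite{va}, the known domains with compact algebraic quotients are essentially Drinfeld's, together with their products, coverings and some projective bundles.

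In this paper we construct a uniformizing formal scheme for each of the remaining split types. Let $G$ be split, simple and simply connected of rank $d$, not of type $A$, and let $X$ be its building. There is no condition on the residue field $k$. In Theorems \ref{main}, \ref{alg} and \ref{tower} we prove the following.
\begin{itemize}
\item[i)] There is a formally smooth, locally noetherian formal scheme $\fx$ of dimension $d+1$ over $k$ with a continuous action of $G$. Its reduced subscheme $D$ is a normal crossings divisor with smooth projective components and dual complex $X$.
\item[ii)] For every torsion-free cocompact lattice $\Gamma$ in $G$ there is a normal projective variety $S_\Gamma$ over $k$ such that $\Gamma\backslash\fx$ is the completion of $S_\Gamma$ along an ample divisor.
\item[iii)] The $S_\Gamma$ form a tower of finite coverings, \'etale over the smooth loci, whose Galois group is the profinite completion of $\Gamma$. The commensurator of $\Gamma$ acts on this tower.
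\end{itemize}
Thus the definite groups of type $G_2$, $F_4$ and $E_8$, for which there are no Shimura data, have Hecke towers of dimension $3$, $5$ and $9$ in every characteristic $p$.

The result differs from Drinfeld's case in two respects. First, $\fx$ has characteristic $p$ even if $K$ is $p$-adic, and it is not a family over a valuation ring. Instead of being a fibre, $D$ supports an ample divisor, and this is what makes the quotients algebraic. Secondly, we only show that $S_\Gamma$ is smooth outside a finite set disjoint from the divisor. We do not know whether this set can be non-empty.

The components of $D$ are compactified Deligne-Lusztig varieties for Coxeter elements. Configurations of this kind are familiar from basic loci of Shimura varieties \cite{gh}. To thicken $D$ we use a deformation problem. In equal characteristic, deformations of local shtukas are studied in \cite{hv}. For $p$-adic fields the general affine Deligne-Lusztig varieties are only perfect schemes \cite{zhu}, so they have no useful tangent spaces. Our deformation problem is modelled on the displays of Zink \cite{zi} and of B\"ultel and Pappas \cite{bp}, including their use of a nilpotence condition. See also \cite{bu} for moduli spaces in characteristic $p$ defined by displays. The theory of \cite{bp} needs a minuscule cocharacter, and $G_2$, $F_4$, $E_8$ have none. We replace it by two points of an alcove at distance at most $1/2$, and by models of parahoric groups which depend on a point of the building and a real parameter.

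The last section contains the analogue for $\fx$ of the reduction map and its section from \cite{be} and \cite{we}.

\section{Notation and conventions}

Let $K$ be a non-archimedean local field with valuation ring $O$, prime element $\pi$ and residue field $k$ of cardinality $q$. The letter $\kappa$ stands for an algebraically closed field containing $k$.

For a perfect $k$-algebra $R$ let $W(R)$ be the flat, $\pi$-adically complete $O$-algebra lifting $R$. If $R$ is only reduced, put $L(R)=W(R^{\rm perf})[1/\pi]$. Its elements have unique Teichm\"uller expansions $\sum\pi^n[c_n]$, and the Frobenius $\sigma$ raises every $c_n$ to the $q$-th power. The series $\sum_{n\geq0}\pi^n[c_n]$ with $c_n^{q^n}\in R$ form a closed $O$-subalgebra $W(R)$, the ring of ramified Witt vectors of $R$.

Let $\bg$ be a simply connected, almost simple Chevalley group over $O$ which is not of type $A$. Its rank is $d\geq2$. Put $G=\bg(K)$. We fix a split maximal torus $\bt$ with root system $\Phi$, root homomorphisms $e_\alpha$ and apartment $A=X_*(\bt)\otimes\R$ in the building $X$. The group $e_\alpha(\pi^nO)$ fixes the half-apartment on which the affine root $\alpha+n$ is non-negative.

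Let $C\subset A$ be a closed alcove, with simple affine roots $a_j$ for $j\in\Delta=\{0,\dots,d\}$. Let $\alpha_j$ be the gradient of $a_j$. There are positive integers $m_j$ with
\[\sum m_ja_j=1,\qquad \sum m_j\alpha_j=0.\]
The vertex $y_i$ of $C$ with $a_i(y_i)\neq0$ has type $i$. The group $G$ preserves types, and $C$ is a fundamental domain for it. Put $\|x\|=\max_{\alpha\in\Phi}|\alpha(x)|$. Then $\|x-x'\|\leq1$ for all $x,x'\in C$.

Since type $A$ is excluded, the affine Dynkin diagram is a tree. We fix a partition $\Delta=\Delta_0\sqcup\Delta_1$ such that no two nodes in the same part are adjacent. The index $\nu$ always runs through $\{0,1\}$.

Products of reduced $k$-schemes are reduced. Hence reduced affine group schemes over $k$, and morphisms between them, can be defined by their points in reduced $k$-algebras. We write $\Af^\infty$ for the spectrum of a polynomial ring in countably many variables.

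\section{Models of parahoric groups}

For a reduced $k$-algebra $R$ and real numbers $\delta,t$ put
\[N^t_\delta(R)=\Big\{\sum_{n+\delta\geq0}\pi^n[c_n]\in L(R):\ c_n^{\,q^{\fl{n+\delta+t}}}\in R\Big\}.\]
This is a closed $O$-submodule, since it has the form $\pi^m\sigma^{l}W(R)$. Multiplying single terms, we find $N^t_\delta N^t_{\delta'}\subseteq N^t_{\delta+\delta'}$. An element of the ring $N^t_0(R)$ is a unit iff $c_0$ is a unit.

The coordinate ring $O[\bg]$ is graded by the conjugation action of $\bt$: a function $f$ has weight $\chi$ if $f(sgs\inv)=\chi(s)f(g)$ for $s\in\bt$. For $x\in C$ we define
\[P_{x,t}(R)=\{g\in\bg(L(R)):\ f(g)\in N^t_{\chi(x)}(R)\mbox{ for all $\chi$ and all $f$ of weight }\chi\}.\]
This is a group, because comultiplication and antipode respect the grading.

Fix a positive system in $\Phi$, and order the factors of the big cell of $\bg$ once and for all. Consider the products, in this order, of an element of $\bt(N_0^t(R))=(N_0^t(R)^\times)^d$ and elements of the groups $e_\alpha(N^t_{\alpha(x)}(R))$. Their Teichm\"uller coefficients $c_a$ are indexed by affine functions $a$ with $a(x)\geq0$. Here $a$ is either an affine root $\alpha+n$, or an integer constant $n$, counted $d$ times. We put
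\[z_a=c_a^{\,q^{\fl{a(x)+t}}}\in R.\]

\begin{prop}\label{models}
i) The functor $P_{x,t}$ is represented by a reduced affine group scheme over $k$. Its group of points in a perfect field $k'$ is the stabilizer of $x$ in $\bg(L(k'))$.

ii) The products above form an open subscheme $U\simeq\Gm^d\times\Af^\infty$ with coordinates $z_a$. The translates $nU$ cover $P_{x,t}$, where $n\in P_{x,t}(k)$ runs through representatives of the Weyl group of $x$.

iii) Let $I_{x,t}\subseteq U$ be given by $z_a=0$ for all $a$ which vanish at $x$ and are negative inside $C$. This is the reduced closed subgroup of $P_{x,t}$ whose geometric points fix $C$.

iv) For $0\leq t<1$ the projection to the reductive quotient $M_x$ is a homomorphism of $k$-group schemes $P_{x,t}\to M_x$. It is Zariski locally a product with fibre $\Af^\infty$, and $I_{x,t}$ is the preimage of the Borel subgroup given by $C$.
\end{prop}

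\pf Choose finitely many homogeneous generators of $O[\bg]$. It suffices to impose the defining conditions on these. The prescribed powers of the coefficients of their values embed $P_{x,t}$ in $\Af^\infty$. Each coefficient of a relation between the generators becomes a polynomial in these coordinates after raising it to a power of $q$. The reduced zero locus of these polynomials represents $P_{x,t}$.

The big cell of $\bg$ is the non-vanishing locus of a function $f$ of weight $0$, namely the product of the highest matrix coefficients of the fundamental representations. As a graded ring, $O[\bg][1/f]$ is a polynomial ring over $O[\bt]$ with one variable of weight $\alpha$ for each root. Hence $U$ is the locus where $f(g)$ is a unit of $N_0^t$, which is open.

Over a perfect field we get a bounded subgroup containing the Iwahori subgroup of $C$. It contains the root group of $a$ iff $a(x)\geq0$. Hence it is the parahoric subgroup of $x$, which is the stabilizer since $\bg$ is simply connected. The covering in ii) and the statement iii) can be checked on geometric points, where they follow from the Bruhat and Iwahori decompositions \cite{bt}.

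If $0\leq t<1$, then $z_a=c_a$ whenever $a(x)=0$. These are the coordinates on the big cell of $M_x$. So on each $nU$ the map to $M_x$ is a coordinate projection. These morphisms glue to a homomorphism, since this holds on geometric points and all schemes involved are reduced.\epf

The Lie algebra of $P_{x,t}$ over $\kappa$ is the product $\lp_{x,t}=\prod_a\kappa\,\partial/\partial z_a$. For $s\geq0$ let $F^s$ be the product of those factors for which the fractional part of $a(x)+t$ is at least $s$. Then $F^0=\lp_{x,t}$ and $F^1=0$. We give the Lie algebra of $I_{x,t}$ the induced filtration.

\begin{prop}\label{filt}
i) The filtration $F^s$ is stable under the adjoint action of $P_{x,t}(\kappa)$.

ii) The map $\sigma$ is an isomorphism $P_{x,t}\to P_{x,t-1}$ which preserves the coordinates and the filtration. As an endomorphism of $P_{x,t}$ it has differential zero.

iii) If $\eta=t'-t-\|x-x'\|\geq0$, then $I_{x,t}(R)\subseteq I_{x',t'}(R)$ for reduced $R$. The differential of the resulting homomorphism maps $F^s$ to $F^{s+\eta}$.
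\end{prop}

\pf For $0\leq s\leq1$ the inclusion $P_{x,t}(R)\subseteq P_{x,t+1-s}(R)$ raises $z_a$ to the $q$-th power if the fractional part of $a(x)+t$ is at least $s$. It preserves the other coordinates. So $F^s$ is the kernel of the differential of a homomorphism, which proves i). Part ii) follows from $\sigma N^t_\delta=N^{t-1}_\delta$ and the case $s=0$.

In iii) we have $a(x')+t'\geq a(x)+t+\eta$ for all $a$, and the inclusion follows from the product decomposition. If the integer parts of $a(x')+t'$ and $a(x)+t$ differ, the differential kills $\partial/\partial z_a$. Otherwise it preserves this vector, and the fractional part grows by at least $\eta$.\epf

\section{Displays attached to an alcove}

The construction rests on the following property of root systems.

\begin{prop}\label{points}
There are rational points $x_0,x_1\in C$ with $\|x_0-x_1\|\leq\frac12$ such that $a_j(x_\nu)=0$ iff $j\in\Delta_\nu$.
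\end{prop}

\pf Choose an inner product invariant under the Weyl group, and put
\[v=\sum_{j\in\Delta_0}m_j\alpha_j=-\sum_{j\in\Delta_1}m_j\alpha_j.\]
Both sums are orthogonal. Prescribe $a_j(x_\nu)=0$ for $j\in\Delta_\nu$, and $a_j(x_\nu)=m_j|\alpha_j|^2/|v|^2$ otherwise. Then $\sum m_ja_j(x_\nu)=1$, so this defines a point of $C$. The formula
\[\alpha(x_1-x_0)=(\alpha,v)/|v|^2\]
holds for all $\alpha_j$, hence for all roots. In the types $B_d$ $(d\geq3)$, $D_d$ $(d\geq 4)$, $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$, some long root $\alpha_j$ has $m_j\geq2$. Hence $|v|\geq2|\alpha|$ for all roots $\alpha$, and the Cauchy-Schwarz inequality applies. In type $C_d$ $(d\geq2)$ we have $v=(\pm2,\dots,\pm2)$ in the usual coordinates, so that $|(\alpha,v)|/|v|^2\leq1/d$.\epf

Fix an irrational number $t_0$ between $0$ and $\frac12$, and put $t_1=t_0+\frac12$. Write
\[P_\nu=P_{x_\nu,t_\nu},\quad I_\nu=I_{x_\nu,t_\nu},\quad P=P_0\times P_1,\quad I=I_0\times I_1.\]
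Let $\li$ be the Lie algebra of $I$. On $\bg(L(R))^2$ consider the automorphism
\[\varphi(g_0,g_1)=(\sigma(g_1),g_0).\]
By \ref{filt} and \ref{points} it induces a homomorphism of group schemes $\varphi:I\to I$. So $I$ acts on $P$ from the right by
\[b\cdot h=\varphi(h)\inv b\,h.\]
By a {\it display} over a scheme or formal scheme over $k$ we mean a morphism to $P$. Note that the base need not be reduced.

The adjoint group of $M_{x_\nu}$ is $PGL_2^{\Delta_\nu}$, so there is a homomorphism $P\to PGL_2^\Delta$. Let $P^i\subset P$ be the subgroup where the $i$-th component is upper triangular. It is a reduced Cartier divisor, and it is stable under the action of $I$. Let $\lp^i$ be its Lie algebra. Then $\lp^i=\li\oplus\lc^i$, where $\lc^i$ is spanned by the $d$ vectors $\partial/\partial z_{-a_j}$ with $j\neq i$. The vector with $j\in\Delta_\nu$ is taken in the factor $P_\nu$.

We identify tangent spaces with Lie algebras by left translation. The differential of $h\mapsto b\cdot h$ at $h=1$ is then $\xi\mapsto\xi-N_b\xi$, where $N_b={\rm Ad}(b\inv)\circ d\varphi$.

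\begin{prop}\label{nilp}
For $b\in P^i(\kappa)$ the map $\li\oplus\lc^i\to\lp^i$, $(\xi,\eta)\mapsto\xi-N_b\xi+\eta$, is bijective.
\end{prop}

\pf Put $x'_\nu=(1-\lambda)x_\nu+\lambda y_i$ for a small $\lambda>0$. None of the numbers $a(x_\nu)+t_\nu$ is an integer, and only finitely many gradients occur. Hence the integer parts of these numbers do not change if we replace $x_\nu$ by $x'_\nu$. Besides, $a_j(x'_\nu)=0$ iff $j\in\Delta_\nu\setminus\{i\}$. Comparing coordinates in \ref{models}, we find
\[I=I_{x'_0,t_0}\times I_{x'_1,t_1},\qquad P^i=P_{x'_0,t_0}\times P_{x'_1,t_1}.\]
Use the filtration of $\lp^i$ given by this description. Since $\|x_0'-x_1'\|\leq(1-\lambda)/2$, Proposition \ref{filt} shows that $N_b$ raises it by at least $\lambda/2$. The coordinate projection ${\rm pr}:\lp^i\to\li$ preserves it. So $N_b\circ{\rm pr}$ is nilpotent, and our map is $1-N_b\circ{\rm pr}$.\epf

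Let $\hat V$ be a noetherian affine formal scheme, formally smooth over $k$, whose reduced subscheme $V$ is of finite type over $k$. We call a display $b:\hat V\to P$ {\it universal} if the map $(z,h)\mapsto b(z)\cdot h$ from $\hat V\times I$ to $P$ is bijective on tangent spaces at $(z,1)$ for every geometric point $z$ of $V$. Points with non-closed image are included here.

\begin{prop}\label{lift}
Let $b$ be universal, and let $R'\to R$ be a surjection of $k$-algebras with nilpotent kernel. Let $z\in\hat V(R)$ and $h\in I(R)$, and let $b'\in P(R')$ be a lift of $b(z)\cdot h$. Then there are unique lifts $z'\in\hat V(R')$ and $h'\in I(R')$ of $z$ and $h$ with $b'=b(z')\cdot h'$.
\end{prop}

\pf We may assume that the kernel $J$ has square zero. Since $I$ is formally smooth, we may also assume that $h=1$. The point $z$ factors through a noetherian closed subscheme ${\rm Spec}\,B$ of $\hat V$. On it, the cotangent map is a homomorphism of projective $B$-modules
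\[\psi:b^*\Omega_P\longrightarrow(\Omega_{\hat V}\otimes B)\oplus(1^*\Omega_I\otimes_kB).\]
The lifts of $(z,1)$ and those of $b(z)$ form torsors under the groups of homomorphisms from these modules to $J$. So it suffices to show that $\psi$ is bijective.

By assumption, $\psi$ is bijective over all residue fields of $B$. Suppose it is not bijective, and take an ideal $\mathfrak a$ which is maximal such that $\psi\otimes B/\mathfrak a$ is not bijective. Since both modules are flat, the five lemma shows that $\mathfrak a$ is prime. The quotient of ${\rm Frac}(B/\mathfrak a)$ by $B/\mathfrak a$ is a filtered union of successive extensions of modules $B/\mathfrak a'$ with $\mathfrak a'\supsetneq\mathfrak a$. Hence $\psi$ becomes bijective after tensoring with this quotient. Now the five lemma gives a contradiction.\epf

\section{A normal crossings variety with dual complex $X$}

Let $\tau$ be a simplex of $X$, and let $J\subset\Delta$ be the complement of its type. The reductive quotient of its stabilizer is a split $k$-group with Dynkin diagram $J$. Let $F_\tau$ be its flag variety. Then $F_\tau(\kappa)$ is the set of alcoves containing $\tau$ in the building over $L(\kappa)$. Denote by ${\rm pr}_\nu$ the projection from $F_\tau$ to the variety of parabolic subgroups of type $J\cap\Delta_\nu$. Its fibres are products of projective lines. Put
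\[D_\tau=\{(c_0,c_1)\in F_\tau^2:\ {\rm pr}_1(c_1)={\rm pr}_1(c_0),\ {\rm pr}_0(c_0)={\rm pr}_0(\sigma c_1)\}.\]
This is the standard compactification of the Deligne-Lusztig variety for the Coxeter element in which the reflections from $\Delta_1$ precede those from $\Delta_0$. We use the following facts, see \cite[\S9]{dl}, \cite{lu} and the summary in \cite[1.1]{mul}.

The variety $D_\tau$ is smooth, projective and geometrically irreducible of dimension $|J|$. For $j\in J$, the condition that the $j$-th reflection does not occur in the two relative positions defines a smooth divisor, and these divisors cross normally. Their intersection over a subset $J'$ of $J$ is the disjoint union of the $D_{\tau'}$, where $\tau'\supseteq\tau$ has additional vertices exactly of the types in $J'$. We call the $D_{\tau'}$ closed strata. Note also that $c_1:D_\tau\to F_\tau$ is a closed immersion, because $({\rm pr}_0,{\rm pr}_1)$ is one.

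Let $D$ be the union of the varieties $D_y$ for all vertices $y$ of $X$, glued along the closed strata. A function on an open subset of $D$ is by definition a family of functions on the $D_y$ which agree on intersections. The group $G$ acts on $D$. The vertices $y$ such that $D_y$ contains a given point $z$ form a simplex $\tau(z)$.

\begin{prop}\label{snc}
$D$ is a reduced scheme. Every closed point $z$ has an affine neighbourhood $V$ with an \'etale map to the hypersurface $\prod_{y\in\tau(z)}u_y=0$ in $\Af^{d+1}$, where the $u_y$ are distinct coordinates and $u_y$ cuts out $D_y\cap V$.
\end{prop}

\pf A union of closed strata in $D_\tau$ is \'etale locally a union of coordinate subspaces. So functions on it are the same as compatible families of functions on the strata. By induction on the dimension, a compatible family on any set of closed strata of $D$ extends locally to $D$. Therefore $D$ is locally obtained by finitely many pushouts along pairs of closed immersions, and these are schemes \cite{sch}.

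Put $\tau=\tau(z)$. Choose a function $u_y$ which vanishes on $D_y$ and, if $\tau\neq\{y\}$, restricts to an equation of $D_\tau$ in $D_{\tau\setminus y}$. Extend \'etale coordinates of $D_\tau$ at $z$ as well. Near $z$, these $d+1$ functions map each closed stratum \'etale to the corresponding coordinate subspace. On both sides the completed local ring is the ring of compatible families in the completed local rings of the strata. Hence the map is \'etale at $z$.\epf

Next we construct displays on $D$. For a reduced $R$, a {\it frame} of a point of $D(R)$ is a pair $g=(g_0,g_1)\in\bg(L(R))^2$ such that $g_\nu C=c_\nu$ at all geometric points. Put $b(g)=\varphi(g)\inv g$. Then $b(gh)=b(g)\cdot h$ for $h\in I(R)$, and $b(\gamma g)=b(g)$ for $\gamma\in G$. We need frames for which $b(g)$ lies in $P(R)$.

For $j\in\Delta$ with $a_j=\alpha_j+n$, map $SL_2(W(R))$ to $\bg(L(R))$ as follows: multiply the upper right entry by $\pi^n$ and the lower left entry by $\pi^{-n}$, and apply the homomorphism $SL_2\to\bg$ of $\alpha_j$. Since this homomorphism respects the gradings, the image lies in $P_{x,t}(R)$ whenever $a_j(x)=0$ and $t\geq0$.

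Fix $y=y_i$. Let $Q_\nu$ be the product of these commuting copies of $SL_2(W(-))$ for $j\in\Delta_\nu\setminus\{i\}$. It maps both to $P_\nu$ and to $P_{y,0}$. Let $Z\to D_y$ be the scheme of triples $(w,p_0,p_1)\in P_{y,0}\times Q_0\times Q_1$ over $(c_0,c_1)$ such that
\[w\mbox{ lifts }c_1,\qquad\sigma(w)p_0\mbox{ lifts }c_0,\qquad\sigma(w)p_0p_1\mbox{ lifts }c_1\]
under $P_{y,0}\to F_y$. This is a tower of three Zariski locally trivial torsors under reduced groups. Hence $Z$ is reduced, and $Z\to D_y$ has local sections.

We call the frames $g=(\sigma(w)p_0,\ \sigma(w)p_0p_1)$ given by points of $Z$ {\it standard}. The element $h=w\inv\sigma(w)p_0p_1$ lies in $I_{y,0}(R)$, and
\begin{equation}\label{bformula}
b(g)=(\sigma(h)\inv p_0,\ p_1).
\end{equation}
Since $\|y-x_0\|\leq1$, Proposition \ref{filt} gives $\sigma(I_{y,0}(R))\subseteq I_0(R)$. Hence $b(g)\in P^i(R)$. For a vertex $\gamma y$ with $\gamma\in G$, the standard frames are by definition the $\gamma g$. This does not depend on $\gamma$, since the stabilizer of $y$ is $P_{y,0}(k)$.

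Any two standard frames $g,g'$ of a point of $D_y(R)$ differ by an element of $I(R)$. Indeed, $w\inv w'\in I_{y,0}(R)$, so that
\[g_0\inv g_0'=p_0\inv\sigma(w\inv w')p_0'\in P_0(R).\]
This element fixes $C$ at all geometric points, so it lies in $I_0(R)\subseteq I_1(R)$. Then $g_1\inv g_1'=p_1\inv(g_0\inv g'_0)p_1'$ lies in $P_1(R)$, and for the same reason in $I_1(R)$.

We call a frame over an affine open subset $V$ of $D$ {\it good} if on each $V\cap D_y$ it is locally the product of a standard frame and a point of $I$.

\begin{prop}\label{frames}
i) Good frames exist locally on $D$, and $G$ permutes them. Any two good frames over $V$ differ by an element of $I(V)$.

ii) If $g$ is good, then $b=b(g)$ is a display over $V$. It maps a component $V\cap D_y$ of type $i$ to $P^i$. For $j\neq i$, the pullback of $P^j$ to $V\cap D_y$ is the boundary divisor of type $j$.

iii) For every geometric point $z$ of $V\cap D_y$, the map $\li\oplus T_zD_y\to\lp^i$ given by $1-N_{b(z)}$ and $db$ is bijective.
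\end{prop}

\pf Membership in $P(V)$ or $I(V)$ can be tested locally and on components, by the definition of the functions on $D$. So in i) only the existence is left to prove. Part ii) follows from (\ref{bformula}), since the $j$-th factor of $(p_0,p_1)$ is upper triangular modulo $\pi$ exactly where the $j$-th reflection does not occur.

On $D_{y_i}\cap D_{y_{i'}}$ there are locally frames which are standard for both vertices. Namely, we can choose $w,p_0,p_1$ as products of elements in the copies of $SL_2$ with $j\neq i,i'$. Now suppose that we have compatible good frames on some of the components through a closed point, and take a standard frame on one more component. On the intersection of this component with the union of the others, the two frames differ by a point of $I$. Since $I\simeq\Gm^{2d}\times\Af^\infty$, this point extends locally to the new component. After multiplying the standard frame by the extension, the frames glue. This proves i) by induction.

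Statement iii) is unchanged if we replace $b$ by $b\cdot h'$ for a morphism $h'$ to $I$. So we may assume that $y=y_i$ and that $g$ is standard. Let $(w,p_0,p_1)\in Z(\kappa)$ be the corresponding point over $z$, with $h$ as above. Formula (\ref{bformula}) defines a morphism $\beta:Z\to P^i$. Since $Z$ is reduced, $\beta$ differs from the pullback of $b$ by the action of a morphism to $I$, which has value $1$ at our point.

For $\eta=(\eta_0,\eta_1)\in\lc^i$ we define a point of $Z$ over the dual numbers $\kappa[\varepsilon]$ by
\[\tilde p_\nu=p_\nu(1+\varepsilon\eta_\nu),\qquad\tilde w=\sigma(w)\tilde p_0\tilde p_1h\inv.\]
Here $\partial/\partial z_{-a_j}$ is lifted to $Q_\nu$ as the tangent vector at $c=0$ of the curve of unipotent matrices with lower left entry $[c]$. The endomorphism $\sigma$ of $P_{y,0}$ has differential zero, so $\sigma(\tilde w)=\sigma(w)$. Hence this is indeed a point of $Z$, and $\tilde w\inv\sigma(\tilde w)\tilde p_0\tilde p_1=h$ is constant. By (\ref{bformula}), $d\beta$ maps this tangent vector to $\eta$.

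Projecting to $D_y$, we have factored the natural map $\lc^i\to\lp^i/(1-N_{b(z)})\li$ as
\[\lc^i\longrightarrow T_zD_y\stackrel{db}{\longrightarrow}\lp^i/(1-N_{b(z)})\li.\]
By \ref{nilp}, the composition is bijective and $1-N_{b(z)}$ is injective on $\li$. Since $\dim\lc^i=d=\dim T_zD_y$, the claim follows.\epf

\section{The formal scheme $\fx$}

Let $D^j$ be the union of the components of $D$ of type $j$. These components are pairwise disjoint.

\begin{thm}\label{main}
There is a locally noetherian formal scheme $\fx$, formally smooth of dimension $d+1$ over $k$, whose reduced subscheme is $D$. In $\fx$ the scheme $D$ is a divisor with simple normal crossings and dual complex $X$.

The action of $G$ on $D$ extends to $\fx$. It is continuous in the sense that each infinitesimal neighbourhood of each quasi-compact open subset of $D$ is fixed pointwise by an open subgroup.
\end{thm}

\pf Let $V$ be a neighbourhood of a closed point $z$ as in \ref{snc}, with a good frame $g$. The \'etale map from $V$ to the hypersurface extends uniquely to an \'etale map from a formal scheme $\hat V$ to the completion of $\Af^{d+1}$ along the hypersurface. We claim that, after shrinking $V$, the display $b=b(g)$ extends to a display $\hat b$ on $\hat V$ with
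\begin{equation}\label{hasse}
\hat b\inv(P^j)=D^j\cap V\quad\mbox{as divisors on $\hat V$, for all }j\in\Delta.
\end{equation}

The point $b(z)$ lies in $P^j$ exactly for the types $j$ of the vertices of $\tau(z)$. We may assume that $b(V)$ avoids the other $P^j$. We may also assume that it lies in a translate of the big cell of $P$ by a $k$-point which belongs to $P^j$ for all types $j$ of $\tau(z)$. Let $y\in\tau(z)$ have type $j$. In this translate, $P^j$ is the zero locus of one coordinate. By \ref{frames} ii), its pullback to $V$ is a unit times $u_y$ near $z$. (If $\tau(z)=\{y\}$, both functions are zero on $V$.) Lift it to $\hat V$ as a unit times $u_y$, and lift all remaining coordinates arbitrarily. This gives (\ref{hasse}).

The display $\hat b$ is universal. Indeed, at a geometric point of a component $D_y$ of type $i$, (\ref{hasse}) shows that $d\hat b$ identifies the normal line of $D_y$ with the normal line of $P^i$. The other directions are covered by \ref{frames} iii).

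Let us call such a triple $(\hat V,g,\hat b)$ a chart. For a second chart $(\hat V',g',\hat b')$ we have $g'=gh$ on $V\cap V'$ with a unique point $h$ of $I$, and $b'=b\cdot h$. Apply \ref{lift} to the infinitesimal neighbourhoods in $\hat V'$ of the affine open subsets of $V\cap V'$. We find a unique pair of morphisms
\[\theta:\hat V'|_{V\cap V'}\to\hat V|_{V\cap V'},\qquad\hat h:\hat V'|_{V\cap V'}\to I\]
which extends $({\rm id},h)$ and satisfies $\hat b'=(\hat b\circ\theta)\cdot\hat h$. By uniqueness, these pairs satisfy the cocycle condition. In particular the $\theta$ are isomorphisms. Gluing all charts, we obtain $\fx$. Every $\gamma\in G$ takes charts to charts and preserves the elements $h$. Hence $G$ acts on $\fx$.

To prove continuity, fix a chart. Let $R=\co(V)$, and let $R'$ be the ring of an infinitesimal neighbourhood of $V$ in $\hat V$. Let $\gamma_n$ be a sequence in $G$ converging to $1$. We may assume that all $\gamma_n$ act trivially on $V$. The elements $h_n=g\inv\gamma_ng\in I(R)$ converge $\pi$-adically to $1$, so each coordinate of $h_n$ eventually equals that of $1$. Hence $(h_n)_n$ is a point of $I$ in the ring of eventually constant sequences in $R$. Apply \ref{lift} to the rings of eventually constant sequences in $R'$ and $R$. It follows that for every $f\in R'$ the sequence $\gamma_nf$ is eventually constant, and by uniqueness its limit is $f$. Since $R'$ is finitely generated, $\gamma_n$ acts trivially on it for large $n$.\epf

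The displays also determine the normal bundles of the components. Consider the $G$-invariant divisor
\[H=(q+3)\sum_{j\in\Delta_0}m_jD^j+(3q+1)\sum_{j\in\Delta_1}m_jD^j.\]

\begin{prop}\label{ample}
The restriction of $\co_\fx(H)$ to every component $D_y$ is ample.
\end{prop}

\pf The argument is an affine version of the computation of line bundles in \cite[\S9]{dl}. A character $\chi$ of $\bt$ induces a character of $I_\nu$ by \ref{models} iv). Applied to the cocycle $\hat h$, it gives a line bundle $\cl_\nu(\chi)$ on $\fx$. Its sections are functions on charts which transform by $f'=\chi(\hat h_\nu)f$.

Let $f_j$ be the function on $P$ obtained from the $j$-th factor $PGL_2$ by dividing the square of the lower left entry by the determinant. Its divisor is $2P^j$, and
\[f_j(b\cdot h)=\begin{cases}\alpha_j(h_0)\,\alpha_j(h_1)^q\,f_j(b),&j\in\Delta_0,\\ \alpha_j(h_0)\,\alpha_j(h_1)\,f_j(b),&j\in\Delta_1.\end{cases}\]
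By (\ref{hasse}), $\co(2D^j)$ is therefore $\cl_0(\alpha_j)\otimes\cl_1(\alpha_j)^q$ in the first case and $\cl_0(\alpha_j)\otimes\cl_1(\alpha_j)$ in the second.

We may assume that $y=y_i$, and we compute in ${\rm Pic}(D_y)\otimes\Q$. Let $\omega_l$ for $l\neq i$ be the fundamental classes on the flag variety $F_y$, and put $\omega_i=0$. Since standard frames lift $(c_0,c_1)$ to $P_{y,0}$, we have
\[\cl_\nu(\chi)|_{D_y}=\sum_l\langle\chi,\alpha_l^\vee\rangle\,c_\nu^*\omega_l.\]
Put $\ell_l=c_1^*\omega_l$. The equations of $D_y$ give $c_0^*\omega_l=\ell_l$ for $l\in\Delta_0$, and $c_0^*\omega_l=q\ell_l$ for $l\in\Delta_1$. Hence, for all $j$ including $j=i$,
\[\co(D^j)|_{D_y}=\begin{cases}(q+1)\ell_j+q\sum_{l\in\Delta_1}\langle\alpha_j,\alpha_l^\vee\rangle\ell_l,&j\in\Delta_0,\\[2pt](q+1)\ell_j+\sum_{l\in\Delta_0}\langle\alpha_j,\alpha_l^\vee\rangle\ell_l,&j\in\Delta_1.\end{cases}\]
Put $E_\nu=\sum_{l\in\Delta_\nu}m_l\ell_l$. The relation $\sum m_j\alpha_j=0$ implies $\sum_{j\in\Delta_\nu}m_j\langle\alpha_j,\alpha_l^\vee\rangle=-2m_l$ for $l\notin\Delta_\nu$. So
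\begin{align*}
\co(H)|_{D_y}&=(q+3)\big((q+1)E_0-2qE_1\big)+(3q+1)\big((q+1)E_1-2E_0\big)\\&=(q-1)^2(E_0+E_1).
\end{align*}
This is the restriction of an ample class on $F_y$ under the closed immersion $c_1$.\epf

\section{Algebraization of the quotients}

Let $\Gamma\subset G$ be a torsion-free cocompact lattice. Such lattices exist whenever $K$ has characteristic zero \cite{bh}.

The group $\Gamma$ acts freely on the vertices of $X$ and preserves types. So an open subset of $D$ which meets only the components belonging to one simplex is disjoint from all its non-trivial $\Gamma$-translates. Hence the quotient $\fx_\Gamma=\Gamma\backslash\fx$ exists, and $\fx\to\fx_\Gamma$ is a local isomorphism. The formal scheme $\fx_\Gamma$ is noetherian, regular and connected. Its reduced subscheme $D_\Gamma$ is a union of finitely many closed subschemes $D_y$, so it is proper over $k$. Its dual complex is $\Gamma\backslash X$. The divisor $H$ descends to $\fx_\Gamma$, and we keep the name $H$ for it.

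\begin{thm}\label{alg}
The graded $k$-algebra $R_\Gamma=\bigoplus_{m\geq0}H^0(\fx_\Gamma,\co(mH))$ is finitely generated, and $S_\Gamma={\rm Proj}\,R_\Gamma$ is a normal, geometrically integral projective variety of dimension $d+1$. It contains $H$ as an ample Cartier divisor, and its completion along $H$ is $\Gamma\backslash\fx$. It is smooth outside a finite set disjoint from $H$.
\end{thm}

\pf We use a classical argument for divisors with ample normal bundle. It is a formal counterpart of Rossi's theorem on pseudoconcave ends, cf.\ \cite{ro,ha}. Put $\cl=\co(H)$ and $R_m=H^0(\fx_\Gamma,\cl^m)$, and let $s\in R_1$ be the canonical section.

By \ref{ample}, $\cl$ is ample on the proper scheme $H$. This scheme is Cohen-Macaulay of pure dimension $d\geq2$. By Serre vanishing and duality, $H^0(H,\cl^m)=0$ for $m\ll0$, and $H^1(H,\cl^m)=0$ for $|m|\gg0$. Consider the exact sequences
\[0\to\cl^{m-1}|_{(n-1)H}\stackrel{s}{\to}\cl^m|_{nH}\to\cl^m|_H\to0.\]
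They show that $R_m$ and $T_m=\varprojlim_nH^1(nH,\cl^m)$ have finite dimension. Projective limits of finite-dimensional spaces are exact, so we get exact sequences
\[0\to R_{m-1}\stackrel{s}{\to}R_m\to H^0(H,\cl^m)\to T_{m-1}\to T_m\to H^1(H,\cl^m).\]
For large $m$ the maps $T_{m-1}\to T_m$ are surjective, so they are eventually bijective. Therefore $R_m/sR_{m-1}=H^0(H,\cl^m)$ for $m\gg0$. It follows that $R_\Gamma/(s)$ is finitely generated, and hence so is $R_\Gamma$.

By induction on $n$, the ring $R_\Gamma/(s^n)$ agrees in large degrees with $\bigoplus_mH^0(nH,\cl^m)$. Hence $s^n$ cuts out the scheme $nH$ in $S_\Gamma$, and the completion of $S_\Gamma$ along $H$ is $\fx_\Gamma$. At every point of $S_\Gamma$ there are non-vanishing elements of $R_\Gamma$ of two consecutive degrees. So $\co(1)$ is an ample line bundle, and $H$ is the divisor of its section $s$.

The connected affine open subsets of $\fx_\Gamma$ are formal spectra of regular domains, and the restriction maps between them are injective. As $\fx_\Gamma$ is connected, $R_\Gamma$ is a domain. A homogeneous fraction which is integral over $R_\Gamma$ is a section of a power of $\cl$ over each of these subsets, so it lies in $R_\Gamma$. Thus $S_\Gamma$ is normal. It is geometrically integral, because every alcove gives a $k$-point.

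Finally, $S_\Gamma$ is regular of dimension $d+1$ along $H$, since its completion is. Its singular locus is then a projective scheme contained in the affine variety $S_\Gamma\setminus H$, hence finite.\epf

\begin{thm}\label{tower}
i) A subgroup $\Gamma'\subseteq\Gamma$ of finite index gives a finite morphism $S_{\Gamma'}\to S_\Gamma$ of degree $[\Gamma:\Gamma']$, which is \'etale over the smooth locus of $S_\Gamma$. If $\Gamma'$ is normal, it is Galois with group $\Gamma/\Gamma'$. In particular, the profinite completion of $\Gamma$ is a quotient of the geometric fundamental group of the smooth locus.

ii) Every $\gamma\in G$ gives isomorphisms $S_\Gamma\to S_{\gamma\Gamma\gamma\inv}$, compatible with these morphisms and with products in $G$. Hence the commensurator of $\Gamma$ acts on the tower $(S_{\Gamma'})_{\Gamma'}$.
\end{thm}

\pf The map $\fx_{\Gamma'}\to\fx_\Gamma$ is finite \'etale of degree $[\Gamma:\Gamma']$. The inclusion $R_\Gamma\subseteq R_{\Gamma'}$ is finite modulo $s$, hence finite by the graded Nakayama lemma. The induced morphism $S_{\Gamma'}\to S_\Gamma$ is \'etale of the stated degree over $H$. So its branch locus is a closed set disjoint from $H$, and thus finite. By purity of the branch locus it contains no smooth point of $S_\Gamma$.

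If $\Gamma'$ is normal, then $\Gamma/\Gamma'$ acts faithfully on $S_{\Gamma'}$, and its ring of invariants in $R_{\Gamma'}$ is $R_\Gamma$. All $S_{\Gamma'}$ are geometrically integral, which gives the statement on fundamental groups. Part ii) follows from the $G$-invariance of $H$.\epf

For example, let $\mathcal G$ be a simply connected, absolutely almost simple group over $\Q$, not of type $A$, which is compact over $\R$ and split at $p$. In the types $G_2$, $F_4$ and $E_8$ every prime $p$ is allowed. For a small compact open subgroup $K^p$ of $\mathcal G(\Af_f^p)$, the group $\Gamma=\mathcal G(\Q)\cap K^p$ is a torsion-free cocompact lattice in $\mathcal G(\Q_p)$. By strong approximation, $\mathcal G(\Q)$ is dense in $\mathcal G(\Af_f^p)$. So these $S_\Gamma$ form a tower of projective varieties over $\mathbb F_p$ with an action of $\mathcal G(\Af_f^p)$, and the Galois group of the tower over $S_\Gamma$ is $K^p$.

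\section{The reduction map to the building}

Let $\hat V={\rm Spf}\,B$ be a chart of $\fx$, and let $u=\prod u_y$ be the equation of $D$ in it. Let $\Omega_V$ be the set of multiplicative non-archimedean seminorms on $B$ which are bounded by $1$ and satisfy $|u|=q\inv$. Equivalently, this is the set of such seminorms with $0<|u|<1$, up to positive powers. It is compact in the topology of pointwise convergence.

Each seminorm has a centre $\{f:|f|<1\}$ in $V$. The seminorms with centre in an affine open subset $V'$ form a closed subspace, which can be identified with $\Omega_{V'}$. So the $\Omega_V$ glue to a locally compact space $\Omega$, on which $G$ acts by homeomorphisms. The same recipe, applied to Drinfeld's formal scheme, gives the Berkovich space of his symmetric domain.

For a point of $\Omega_V$ the numbers $-\log_q|u_y|$ are non-negative and have sum $1$. They do not depend on the choice of the equations $u_y$, because units have absolute value $1$. Taking them as barycentric coordinates, we obtain a map
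\[r:\Omega\longrightarrow X.\]

In the other direction we use monomial valuations, as in \cite{th}. Let $\tau$ be a simplex, and choose a chart around a closed point $z$ with $\tau(z)=\tau$. The completion of $B$ along $D_\tau$ is a power series ring in the $u_y$, $y\in\tau$, over the domain $\co(V\cap D_\tau)$. For a point of the closed simplex $\tau$ with barycentric coordinates $w=(w_y)$, put
\[\Big|\sum_\mu c_\mu u^\mu\Big|_w=\max\{q^{-\langle\mu,w\rangle}:\ c_\mu\neq0\}.\]
This is a point of $\Omega_V$. It has an intrinsic description. Let $\tau'$ be the smallest face containing $w$. Then $|f|_w\leq q^{-c}$ iff, in the localization of $B$ at the generic point of $D_{\tau'}$, the function $f$ lies in the ideal generated by the monomials of weight at least $c$. Hence the seminorm is independent of all choices, and we obtain a map
\[\iota:X\longrightarrow\Omega.\]

\begin{prop}
The maps $r$ and $\iota$ are continuous and $G$-equivariant, the map $r$ is proper, and $r\circ\iota$ is the identity. Thus $\iota$ identifies the building with a closed retract of $\Omega$.
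\end{prop}

\pf Both maps are equivariant, since they are defined in terms of the pair $(\fx,D)$. The functions $|u_y|$ are continuous, so $r$ is continuous. A point lying over a closed simplex $\tau$ has its centre in one of the $D_y$ with $y\in\tau$. These components are covered by finitely many charts, so $r\inv(\tau)$ is compact.

For fixed $f$, the maximum defining $|f|_w$ is attained among the finitely many minimal exponents $\mu$ occurring in $f$. Hence $\iota$ is continuous on every closed simplex. Finally, $|u_y|_w=q^{-w_y}$ gives $r\circ\iota={\rm id}$, and a retract of a Hausdorff space is closed.\epf

\end{document}
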